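\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dvol}{\mathrm{dvol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathcal R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}

\begin{document}

\title[Singularities of the Donaldson flow]{Singularity formation along the Donaldson geometric flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Donaldson geometric flow is a gradient flow of symplectic forms on a closed Riemannian four-manifold, proposed as an approach to the uniqueness of symplectic structures. We show that long time existence fails for this flow. On every closed real analytic Riemannian four-manifold, every isotopy class of symplectic forms contains an initial form whose flow becomes singular at a single point in finite time. This includes $\mathbb{CP}^2$, flat tori and Ricci-flat K3 surfaces, where the initial energy can be taken arbitrarily close to the absolute minimum.
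\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented Riemannian four-manifold. All symplectic forms $\rho$ are assumed to induce the given orientation, so that $\frac12\rho\wedge\rho=u\,\dvol$ with $u>0$. The {\it Donaldson geometric flow} is the equation
\begin{equation}\label{flow}
\partial_t\rho=d*^\rho d\Theta^\rho,\qquad \Theta^\rho=*\frac{\rho}{u}-\frac12\Big|\frac\rho u\Big|^2\rho .
\end{equation}
Here $*$ is the Hodge star of $g$, and $*^\rho$ is the Hodge star of a second metric with the same volume form, characterized by
\begin{equation}\label{star}
\iota_W\rho\wedge *^\rho\iota_V\rho=g(V,W)\,u\,\dvol
\end{equation}
for all vectors $V,W$. The flow preserves the cohomology class of $\rho$, and is the negative gradient flow of the energy
$$E(\rho)=\int_M\frac{|\rho^+|^2}{u}\,\dvol .$$

Donaldson \cite{D} discovered \eqref{flow} on hyperk\"ahler surfaces, as the gradient flow of the square of a moment map. A detailed account for general $(M,g)$ was given by Krom and Salamon \cite{KS}. The hope was to show that on hyperk\"ahler surfaces, or on $\mathbb{CP}^2$, any two cohomologous symplectic forms are {\it isotopic}, meaning joined by a path of cohomologous symplectic forms.

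Several facts support this hope. A symplectic form compatible with $g$ is the unique absolute minimum of $E$ in its class, and on $\mathbb{CP}^2$ the Fubini-Study form is the only critical point in its class \cite{KS}. Krom \cite{K} proved that every symplectic form is the initial value of a unique smooth solution on a maximal interval $[0,T)$, $T>0$. When $g$ and the initial form are both K\"ahler for the same complex structure, \eqref{flow} becomes the $J$-flow, which exists for all time by work of Chen \cite{Ch}.

Krom and Salamon single out long time existence as a key open problem. To our knowledge no finite time singularity of \eqref{flow} was known. Our main result shows that such singularities occur in every isotopy class.

\begin{theorem}\label{main}
Suppose $(M,g)$ is real analytic. Let $\omega$ be a symplectic form on $M$, and let $\delta>0$. There is a symplectic form $\rho_0$, isotopic to $\omega$ and with $E(\rho_0)<E(\omega)+\delta$, for which the flow \eqref{flow} has maximal existence time $T<\delta$. Moreover, there is a constant $C$ such that
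$$\frac1{C(T-t)}\leq\max_M u\leq\frac C{T-t},\qquad |\rho_t|\leq Cu,$$
and a point $p$ such that $\rho_t$ converges in $C^2_{loc}(M\setminus\{p\})$ to a symplectic form as $t\to T$.
\end{theorem}

Einstein metrics are real analytic \cite{DK}. Thus the theorem applies to the Fubini-Study metric on $\mathbb{CP}^2$, to flat tori, and to all Ricci-flat K3 surfaces, which are the cases for which the flow was intended. Taking $\omega$ to be the K\"ahler form, we see that singularities are not ruled out by the isotopy class of $\rho_0$, nor by assuming its energy is nearly minimal.

The idea comes from the work of Chan and Jacob \cite{CJ} on the line bundle mean curvature flow. They use Calabi symmetry to view a solution as a graph, pass to an equation which still makes sense when the curve is not a graph, and use two barriers to make the curve turn vertical. We first carry out this argument for \eqref{flow}. It gives a simple example which needs no analyticity.

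\begin{theorem}\label{main2}
Let $M$ be the blowup of $\mathbb{CP}^2$ at a point, with the opposite of its complex orientation, and let $g$ be any smooth $U(2)$-invariant K\"ahler metric. Every class containing a $U(2)$-invariant symplectic form contains one for which \eqref{flow} becomes singular in finite time.
\end{theorem}

In general we follow Donaldson and write $\rho_t=(f_t^{-1})^*\sigma$ for a fixed form $\sigma$ and diffeomorphisms $f_t$. The equation for $f_t$ makes sense for arbitrary maps. We show that $f_t$ stays regular while its Jacobian reaches zero, so that the graph of $f_t^{-1}$ turns vertical.

The difficulty is that the equation for $f_t$ stops being parabolic at exactly this moment, and its energy estimate loses half a derivative in one direction. A circle symmetry can remove that direction, but a K3 surface has none. Instead we use a Hamiltonian vector field $Z$ which is an approximate symmetry at the singular point. We prove that $f_t$ is analytic along $Z$, with radius a large multiple of its minimal Jacobian, and the shrinking of this radius pays for the lost half derivative. Trading analyticity for derivatives is a classical device, see \cite{Ni} and, for norms with a time dependent radius, \cite{FT}. What is special here is the choice of $Z$, which keeps the complexified equation parabolic at this radius.

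Theorem \ref{main} can be compared with results of Neves \cite{Ne} and Sz\'ekelyhidi \cite{Sz}, who found singularities of the Lagrangian mean curvature flow in the Hamiltonian isotopy class of a special Lagrangian. As in that setting, the result does not rule out using the flow with surgeries. We do not know how to continue \eqref{flow} past the singular time. We also do not know if Theorem \ref{main} holds for all smooth metrics.

In Section \ref{maps} we rewrite \eqref{flow} as a flow of maps. Section \ref{calabi} contains the proof of Theorem \ref{main2}. In Section \ref{estimates} we prove our estimates near a vertical tangency, and in Section \ref{general} we construct the initial data and prove Theorem \ref{main}.

\section{The flow of maps}\label{maps}

Fix a symplectic form $\sigma$ on $M$, with Poisson bracket $\{\cdot,\cdot\}$ and Liouville measure $\nu=\frac12\sigma\wedge\sigma$. We will often integrate by parts using $\int\{v,w\}z\,\nu=\int v\{w,z\}\,\nu$.

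Embed $(M,g)$ isometrically in $\mathbb R^d$, with second fundamental form $\II$. For a smooth map $f:M\to M$ with components $f^1,\dots,f^d$, let $X_b=\{f^b,\cdot\}$. Summing over repeated indices, define
$$\mathcal E(f)=\frac14\int_M\{f^a,f^b\}\{f^a,f^b\}\,\nu,\qquad \R(f)=X_bX_bf-\II_f(X_bf,X_bf).$$
Thus $\R(f)$ is the part of $X_bX_bf$ tangent to $M$. Integration by parts shows that the derivative of $\mathcal E$ along a variation $v$ of $f$ is $-\int\langle\R(f),v\rangle\,\nu$. In particular $\R$ does not depend on the embedding.

If $\phi$ is a symplectomorphism of $\sigma$, then $\mathcal E(f\circ\phi)=\mathcal E(f)$. Applying this to the variations $v=\{y,f\}$, with $y$ an arbitrary function, gives the second of the identities
\begin{equation}\label{gauge}
\R(f\circ\phi)=\R(f)\circ\phi,\qquad \{f^b,\R^b(f)\}=0 .
\end{equation}
Finally, define the Jacobian $J=J(f)$ by $f^*\dvol=J\nu$.

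The following lemma is Donaldson's original point of view \cite{D,KS}, written in terms of brackets.

\begin{lemma}\label{lift}
If $f$ is an orientation preserving diffeomorphism and $f^*\rho=\sigma$, then
$$u\circ f=1/J,\qquad E(\rho)=\mathcal E(f)+\mathrm{Vol}(M).$$
If $\rho_t$ solves \eqref{flow} on $[0,T)$ and $f_0^*\rho_0=\sigma$, there are diffeomorphisms $f_t$, starting at $f_0$, with $f_t^*\rho_t=\sigma$ and
\begin{equation}\label{mapflow}
\partial_tf=\R(f).
\end{equation}
\end{lemma}

\begin{proof}
The first identity is immediate. At a point write $\rho=\lambda_1e^{12}+\lambda_2e^{34}$ in an oriented orthonormal frame, so $u=\lambda_1\lambda_2$. The matrix $\{f^a,f^b\}$ is the Poisson bivector of $\rho$. Hence
\begin{equation}\label{density}
\tfrac12\{f^a,f^b\}\{f^a,f^b\}=\lambda_1^{-2}+\lambda_2^{-2}=|\rho|^2/u^2,
\end{equation}
and $\mathcal E(f)=\int\frac{|\rho|^2}{2u}\dvol$. Since $|\rho^+|^2=\frac12|\rho|^2+u$, the second identity follows. This formula also shows that the derivative of $E$ in the direction $\hat\rho$ is $\int\Theta^\rho\wedge\hat\rho$.

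Now define $V_t$ by $\iota_V\rho=-*^\rho d\Theta^\rho$, and solve $\partial_tf=V\circ f$. Then $f_t^*\rho_t$ is constant by \eqref{flow}. A variation $W\circ f$ of $f$ changes $\rho$ by $-d\iota_W\rho$. Using $d\Theta^\rho=*^\rho\iota_V\rho$ and \eqref{star}, the resulting derivative of $\mathcal E$ is
$$\int_M d\Theta^\rho\wedge\iota_W\rho=-\int_M g(V,W)\,u\,\dvol=-\int_M\langle V\circ f,W\circ f\rangle\,\nu .$$
Therefore $V\circ f=\R(f)$.
\end{proof}

\section{A finite time singularity under Calabi symmetry}\label{calabi}

Let $(M,g)$ be as in Theorem \ref{main2}. The complement of the two $U(2)$-invariant curves is $(1,a)\times S^3$, and after scaling the K\"ahler form is $d(x\eta)$. Here $x\in[1,a]$ is the momentum coordinate and $\eta$ is the standard contact form. The function $\Phi=|\nabla x|^2$ is a smooth function of $x\in[1,a]$, positive in the interior.

The invariant closed two-forms are $\rho=d(y(x)\eta)$, with $y$ smooth on $[1,a]$. The class of $\rho$ determines $y(1)$ and $y(a)$, and its eigenvalues with respect to the K\"ahler form are $y'$ and $y/x$. Thus $\rho$ is symplectic for our orientation exactly when $yy'<0$. The flow commutes with $\rho\mapsto-\rho$, so we may assume $y>0>y'$. Write $x=h(y)$ for the inverse function, which is strictly decreasing.

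By uniqueness the flow preserves the symmetry. By \eqref{density}, up to a common constant factor,
$$\mathcal E=\frac12\int\Big(h_y^2+\frac{h^2}{y^2}\Big)y\,dy,$$
and the squared $L^2(\nu)$ norm of a radial variation $\psi$ of $h$ is $\int\psi^2\Phi(h)^{-1}y\,dy$. Lemma \ref{lift} therefore gives
\begin{equation}\label{heq}
h_t=\Phi(h)\Big(h_{yy}+\frac{h_y}y-\frac h{y^2}\Big).
\end{equation}
For increasing $h$ this is the $J$-flow under the Calabi ansatz, studied in \cite{FL}. It is also the limit, as $y$ is scaled to infinity, of the equation for the inverse graph in \cite{CJ}.

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $x_*\in(1,a)$, points $y_1<y_2$, and $r>0$ such that $I=[y_1-r,y_2+r]$ lies in the interior of the domain of $h$. Set
$$b_i=\Phi(x_*)x_*/y_i^2,\qquad \beta=(b_1-b_2)/4>0,\qquad K=a/r^4.$$
For small $\varepsilon>0$, choose a smooth initial function with the prescribed boundary values, with $h_y<0$, and with $|h-x_*|<\varepsilon$ on $I$. Consider the barriers
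\begin{align*}
\overline h&=x_*+\varepsilon-(b_1-\beta)t+Ke^{Bt}(y-y_1)^4, &|y-y_1|\leq r,\\
\underline h&=x_*-\varepsilon-(b_2+\beta)t-Ke^{Bt}(y-y_2)^4, &|y-y_2|\leq r.
\end{align*}
We claim that if $B$ is large and $\varepsilon$ is small, then $\underline h<h<\overline h$ on the respective intervals for $t\leq\varepsilon/\beta$, as long as the flow exists.

These inequalities hold at $t=0$. They also hold at the ends of the intervals, since $1\leq h\leq a$. Suppose $h$ first touches $\overline h$ at an interior point $y=y_1+s$, at a time $t\leq1/B$. There \eqref{heq} gives
$$-b_1+\beta+BKs^4\leq\overline h_t\leq h_t\leq -b_1+C_0(\varepsilon+t+|s|),$$
where $C_0$ is independent of $B$ and $\varepsilon$. Choose $B$ so that $C_0|s|\leq\beta/2+BKs^4$ for all $s$. Then choose $\varepsilon$ so that $\varepsilon/\beta\leq1/B$ and $C_0(\varepsilon+\varepsilon/\beta)<\beta/2$. This gives a contradiction. The argument for $\underline h$ is the same with the inequalities reversed.

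It follows that
$$h(y_1,t)-h(y_2,t)<2\varepsilon-2\beta t.$$
The left side is positive while $\rho_t$ is symplectic, so $T\leq\varepsilon/\beta$.
\end{proof}

The mechanism is local. At a point where $h_y=h_{yy}=0$, equation \eqref{heq} gives $h_{yt}=\Phi(h)(h_{yyy}+2h/y^3)$. The last term pushes $h_y$ away from zero when $h$ is increasing, which is the K\"ahler case, and through zero when $h$ is decreasing. We now look for the same behavior without symmetry.

\section{Estimates near a vertical tangency}\label{estimates}

In this section $(M,g)$ and $\sigma$ are real analytic. By \cite{GJ}, a compact real analytic Riemannian manifold has a real analytic isometric embedding in some $\mathbb R^d$, and we use such an embedding. We extend $\II$ to a holomorphic family of bilinear maps on $\mathbb C^d$, defined on the $2r_0$-neighborhood of $M$ in $\mathbb C^d$ for some $r_0>0$. Then $\R$ makes sense for maps into this neighborhood.

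Let $\dot J(f)$ be the derivative of $J$ at $f$ in the direction $\R(f)$. It depends on three derivatives of $f$. We call a real analytic map $f_*:M\to M$ a {\it turning map} if:
\begin{enumerate}
\item $J(f_*)\geq0$, with a single zero $x_*$, at which its Hessian is positive definite;
\item $df_*$ has rank three at $x_*$;
\item $\dot J(f_*)(x_*)=-2c$ for some $c>0$.
\end{enumerate}
Fix such a map. We write $|Xv|^2=\sum_b|X_bv|^2$. The first step is to find the vector field which replaces the symmetry.

\begin{lemma}\label{Z}
There is a real analytic Hamiltonian vector field $Z=\{\mu,\cdot\}$ and a constant $C_2$ such that, for all $f$ sufficiently $C^1$-close to $f_*$ and all complex functions $v$,
\begin{equation}\label{span}
|\nabla v|\leq C_2(|Xv|+|Zv|),\qquad J\,|\nabla v|\leq C_2|Xv|.
\end{equation}
For each $\kappa'>0$ there is a constant $C_{\kappa'}$ such that, for all $f$ in a $C^2$-neighborhood of $f_*$ depending on $\kappa'$,
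\begin{equation}\label{almost}
|\{Zf,v\}|\leq\kappa'|\nabla v|+C_{\kappa'}|Xv|.
\end{equation}
\end{lemma}

\begin{proof}
Work in Darboux coordinates at $x_*$, and let $e$ span the kernel of $df_*$. Choose $d\mu(x_*)$ with $d\mu(e)\neq0$. This fixes $Z(x_*)$. At $x_*$ we have
$$\partial_e(Zf_*)=D^2f_*(e,Z)+df_*(\partial_eZ).$$
The first term lies in the image of $df_*$. Indeed, its component normal to $M$ is $\II(df_*e,df_*Z)=0$. Since $df_*$ has corank one, its component along the cokernel of $df_*$ in $TM$ is a multiple of $dJ(Z)$, which vanishes at the minimum of $J$.

The vector $\partial_eZ$ is $\sigma$-dual to $D^2\mu(e,\cdot)$, which we may prescribe freely. So we can choose the $2$-jet of $\mu$ to make $\partial_e(Zf_*)=0$. We take $\mu$ to be a polynomial on $\mathbb R^d$ whose restriction to $M$ has this $2$-jet.

It is enough to prove the inequalities for real $v$. If $W$ is the Hamiltonian vector field of $v$, then $|\nabla v|$ is comparable to $|W|$, and
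$$|Xv|=|df(W)|,\qquad |Zv|=|d\mu(W)|,\qquad|\{Zf,v\}|=|d(Zf)(W)|.$$
The only direction annihilated by $df_*$ is $e$, and there $d\mu\neq0$ and $d(Zf_*)=0$. Compactness of the unit tangent bundle gives \eqref{almost} and the first inequality in \eqref{span}. The second holds because the smallest singular value of $df$ is at least a fixed multiple of $J$.
\end{proof}

Now let $f=f_t$ be a smooth solution of \eqref{mapflow}, let $\tau(t)\in(0,1]$ be Lipschitz, and let $N\geq0$ be an integer. On $Y=M\times S^1$, with $s=e^{i\vartheta}\in S^1$, define
$$F=\sum_{k=0}^NF_ks^k,\qquad F_k=\frac{\tau^k}{k!}Z^kf.$$
This is the Taylor polynomial in $s$ of $f\circ\exp(\tau sZ)$. Brackets, $\nabla$, and $X_b=\{f^b,\cdot\}$ act in the $M$ variables. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Hermitian product and norm of $L^2(Y)$.

Let $P$ be the orthogonal projection onto the modes $1,s,\dots,s^N$, and set
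$$\Lambda=-i\partial_\vartheta,\qquad \mathcal T=\partial_t-\frac{\dot\tau}\tau\Lambda .$$
Suppose $|F-f|\leq r_0$ on $Y$. Then the same bound holds for $|s|\leq1$, and $\R(F)$ is holomorphic in $s$ on the disc. Since $\exp(\tau sZ)$ is symplectic for real $s$, comparing Taylor coefficients at $s=0$ in \eqref{gauge} gives
\begin{equation}\label{Feq}
\mathcal TF=P\R(F),\qquad P\{F^b,\R^b(F)\}=0.
\end{equation}

Choose Hamiltonian vector fields $D_1,\dots,D_l$ which span $TM$ at each point, and let $D_0=\partial_\vartheta$. The operators $D_j$ and $\mathcal T$ are derivations of the bracket and commute with $P$. For a word $I$ in the letters $0,\dots,l$, let $D^I$ be the corresponding composition. Then
$$D^I\{v,w\}=\sum_{L\subset I}\{D^Lv,D^{I\setminus L}w\},$$
where the sum is over subwords.

Because of its invariance under symplectomorphisms, equation \eqref{mapflow} gives no dissipation for the divergence $X_bD^IF^b$. We control this term separately through
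$$w_I=P\sum_{L\subset I,\ |L|\leq1}\{D^LF^b,D^{I\setminus L}F^b\}.$$
For $m\geq20$, summing over $|I|\leq m$, define
\begin{align*}
\Hh&=\sum\big(\|D^IF\|^2+\|w_I\|^2\big), &\D&=\sum\|XD^IF\|^2,\\
\Hh'&=\sum\big(\|\Lambda^{1/2}D^IF\|^2+\|\Lambda^{1/2}w_I\|^2\big), &\B^2&=\sum\|(1+\Lambda)^{-1/2}\nabla D^IF\|^2 .
\end{align*}
Note that $\Hh$ controls the square of the $H^m(Y)$ norm of $F$.

\begin{lemma}\label{energy}
Set $\kappa=1/(10d)$. Suppose $|F-f|\leq r_0$, $\|F\|_{C^{m-6}(Y)}\leq K$, and
\begin{equation}\label{elliptic}
|\{F-f,v\}|\leq\kappa|Xv|\quad\text{for all complex functions }v.
\end{equation}
Then, for almost every $t$,
$$\frac12\dot\Hh-\frac{\dot\tau}\tau\Hh'+\frac12\D\leq C\Hh+C(\Hh+\Hh')^{1/2}\B,$$
where $C$ depends on $m$ and $K$, but not on $N$ or $\tau$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ denote any finite sum of terms $\beta D^LF^a$ and $\beta D_jD^LF^a$, where $|L|\leq m$, $j\geq1$, and $|\beta|+|\partial_\vartheta\beta|\leq C$. Multiplication by $\bar\beta$ is bounded on $L^2(S^1)$ and $H^1(S^1)$, hence on $H^{1/2}(S^1)$. So if $z$ is one of the functions $D^IF$ or $w_I$, then
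\begin{equation}\label{error}
|\langle\mathcal O,z\rangle|\leq C\Hh+C(\Hh+\Hh')^{1/2}\B .
\end{equation}

The terms which arise below are products of derivatives of $F$, with coefficients depending smoothly on the point of $M$ and on $F$. Each contains at most $m+6$ derivatives in total, so all of its factors but one carry at most $m/2+3\leq m-7$ derivatives. A factor can carry more than $m$ derivatives only if it sits inside a bracket, and then one of them is tangent to $M$. Consequently every such term is of type $\mathcal O$, unless some factor carries $m+2$ or more derivatives.

Let $v=D^IF$. By \eqref{Feq},
$$\frac12\frac d{dt}\|v\|^2-\frac{\dot\tau}\tau\|\Lambda^{1/2}v\|^2=\mathrm{Re}\langle D^I\R(F),v\rangle,$$
and by the previous paragraph
$$D^I\R^a(F)=\big\{F^b,\{F^b,v^a\}-\{F^a,v^b\}\big\}+\mathcal O.$$
Integrating by parts, the first term contributes
$$-\mathrm{Re}\big\langle\{F^b,v^a\}-\{F^a,v^b\},\{\bar F^b,v^a\}\big\rangle.$$
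Condition \eqref{elliptic} also holds for $\bar F$, by conjugation. So this expression is at most
$$-(1-4\kappa-2\kappa^2)\|Xv\|^2+\mathrm{Re}\langle X_av^b,X_bv^a\rangle .$$
The $X_b$ are skew-adjoint, and $[X_a,X_b]$ is a vector field on $M$ with bounded coefficients. Hence
$$\langle X_av^b,X_bv^a\rangle=\|X_bv^b\|^2+\langle\mathcal O,v\rangle .$$

Since $PX_bv^b=X_bv^b$, the definition of $w_I$ gives
$$X_bv^b=w_I-P\{F^b-f^b,v^b\}-P\sum_{|L|=1}\{D^LF^b,D^{I\setminus L}F^b\}.$$
No factor in the last sum has more than $m$ derivatives. Therefore
$$\|X_bv^b\|^2\leq 3d\kappa^2\|Xv\|^2+C\Hh.$$
By our choice of $\kappa$, we conclude that
$$\frac12\frac d{dt}\|v\|^2-\frac{\dot\tau}\tau\|\Lambda^{1/2}v\|^2+\frac12\|Xv\|^2\leq C\Hh+C(\Hh+\Hh')^{1/2}\B .$$

We turn to $w_I$. Inside the projection $P$ we may replace $\mathcal TF$ by $\R(F)$, as these are holomorphic in $s$ and agree to order $N$. Applying $D^I$ to the second identity in \eqref{Feq} and subtracting, we find
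$$\mathcal Tw_I=P\sum_{|L|\leq1}\{D^L\R^b(F),D^{I\setminus L}F^b\}-P\sum_{|L|\geq2}\{D^LF^b,D^{I\setminus L}\R^b(F)\}.$$
Here $\R(F)$ is differentiated at most $m-1$ times, and the other factor at most $m+1$ times. Thus $\mathcal Tw_I=P\mathcal O$. Pair this with $w_I$, use \eqref{error}, and sum both estimates over $I$.
\end{proof}

The quantity $\B$ is the half derivative which the energy estimate loses. The next lemma shows that it is controlled by the radius $\tau$. Let
$$\epsilon(t)=\min_MJ(f_t).$$

\begin{lemma}\label{absorb}
Assume the hypotheses of Lemma \ref{energy} with $m=20$. Assume also that \eqref{span} holds, that $\epsilon>0$, and that $N\epsilon^2\geq1$. Then
$$\frac12\dot\Hh\leq\frac{C_1}\tau\Hh+\frac{C_1+\dot\tau}\tau\Hh',$$
where $C_1$ depends on $K$, but not on $N$, $\tau$ or $\epsilon$.
\end{lemma}

\begin{proof}
The $k$-th mode of $D^IF$ is $(D^IF)_k=(ik)^jD^{I'}F_k$, where $I'$ is $I$ with its $j$ zeros removed. The commutator $[Z,D^{I'}]$ has order at most $|I'|$. For $k<N$ we have $ZF_k=(k+1)F_{k+1}/\tau$, and so
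$$\|Z(D^IF)_k\|\leq\frac{k+1}\tau\|(D^IF)_{k+1}\|+Ck^j\|F_k\|_{H^{|I'|}(M)} .$$
Use this with the first inequality of \eqref{span} for the modes $k<N$. For the top mode, the second inequality of \eqref{span} gives
$$(1+N)^{-1}\|\nabla(D^IF)_N\|^2\leq C_2^2\,\|X(D^IF)_N\|^2 .$$
Summing over $k$ and $I$, we obtain
$$\B^2\leq C(\D+\Hh+\tau^{-2}\Hh').$$
Since $\tau\leq1$, the right side of the inequality in Lemma \ref{energy} is then at most $\frac12\D+C_1\tau^{-1}(\Hh+\Hh')$.
\end{proof}

We can now follow the flow up to the time when its Jacobian vanishes.

\begin{proposition}\label{turn}
Let $f_*$ be a turning map and let $R>0$. Suppose $f_0$ is an orientation preserving diffeomorphism with
\begin{equation}\label{cauchy}
\|Z^kf_0\|_{C^{21}}\leq R^{k+1}k!\quad\text{for all }k\geq0,
\end{equation}
which is sufficiently close to $f_*$ in $C^{14}$, depending on $R$. Then the solution of \eqref{flow} with $f_0^*\rho_0=\sigma$ has finite maximal time $T$, and
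$$c(T-t)\leq\epsilon(t)\leq3c(T-t).$$
The maps $f_t$ of Lemma \ref{lift} converge in $C^{14}$ as $t\to T$, and $\|f_t-f_0\|_{C^{14}}\leq C\epsilon(0)$, with $C$ independent of $f_0$.
\end{proposition}

\begin{proof}
Write $\epsilon_0=\epsilon(0)$, which tends to zero as $f_0\to f_*$. We begin by fixing constants.

If $f_t$ is $C^3$-close to $f_*$, then every minimum point of $J(f_t)$ is close to $x_*$. Since $\epsilon$ is locally Lipschitz, and its derivative equals $\dot J$ at a minimum point almost everywhere, we then have
\begin{equation}\label{speed}
-3c\leq\dot\epsilon\leq-c .
\end{equation}
Take $m=20$ and $K=\|f_*\|_{C^{14}}+2$, and let $C_1$ be given by Lemma \ref{absorb}. Set
$$A=4C_1/c,\qquad\tau(t)=A\epsilon(t),\qquad\kappa'=\kappa/(2AC_2).$$
Choose $\delta_1\in(0,1)$ so that \eqref{span}, \eqref{almost} and \eqref{speed} hold within distance $\delta_1$ of $f_*$ in $C^{14}$. Assume $\|f_0-f_*\|_{C^{14}}\leq\delta_1/4$.

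If $\epsilon_0$ is small, then $\tau(0)\leq\min\{1,1/(2R)\}$. Then \eqref{cauchy} bounds $F$ in $C^{21}(Y)$ at time zero, so $\Hh(0)\leq H_0$ for a constant $H_0$ depending only on $R$. Below, constants are independent of $N$, $t$ and $f_0$.

Fix $T'<T$, and choose $N\geq2$ with $N\epsilon^2\geq1$ on $[0,T']$. We claim that on this interval
\begin{equation}\label{boot}
\|f_t-f_*\|_{C^{14}}\leq\delta_1,\qquad\Hh(t)\leq2H_0(\epsilon_0/\epsilon)^{1/2}.
\end{equation}
Both inequalities are strict at $t=0$. By continuity it is enough to show that if they hold on $[0,t_1]$, then they are strict there. So assume \eqref{boot} on $[0,t_1]$. Then $\epsilon\leq\epsilon_0$ and $\|F\|_{H^{20}(Y)}\leq C(\epsilon_0/\epsilon)^{1/4}$.

We first check the hypotheses of Lemma \ref{energy}. We have
$$F-f=\sum_{k=1}^N\frac\tau kZF_{k-1}s^k,\qquad F-f-\tau sZf=\sum_{k=2}^N\frac{\tau^2}{k(k-1)}Z^2F_{k-2}s^k .$$
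The Sobolev embedding $H^j(Y)\subset C^{j-3}(Y)$ and the bound $\tau\|F\|_{H^{20}}\leq C\epsilon_0$ therefore give
$$\|F-f\|_{C^{14}}\leq C\epsilon_0,\qquad\|F-f-\tau sZf\|_{C^1}\leq C\epsilon_0\tau .$$
For small $\epsilon_0$, the first estimate shows $|F-f|\leq r_0$ and $\|F\|_{C^{14}}\leq K$. The second, together with \eqref{almost} and \eqref{span}, shows
\begin{align*}
|\{F-f,v\}|&\leq A\epsilon\big((\kappa'+C\epsilon_0)|\nabla v|+C_{\kappa'}|Xv|\big)\\
&\leq\big(AC_2\kappa'+C\epsilon_0\big)|Xv|\leq\kappa|Xv|.
\end{align*}
This is \eqref{elliptic}.

Now apply Lemma \ref{absorb}. By \eqref{speed} we have $\dot\tau\leq-4C_1$, so the term containing $\Hh'$ can be dropped, and
$$\dot\Hh\leq\frac{2C_1}{A\epsilon}\Hh=\frac c{2\epsilon}\Hh\leq-\frac{\dot\epsilon}{2\epsilon}\Hh .$$
Thus $\Hh\leq H_0(\epsilon_0/\epsilon)^{1/2}$, which improves the second inequality in \eqref{boot}.

For the first, note that each term in $\nabla^{14}\R(f)$ has at most one factor with more than $14$ derivatives. Hence
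\begin{equation}\label{dtf}
\|\partial_tf\|_{C^{14}}\leq C\|f\|_{C^{16}}\leq C(\epsilon_0/\epsilon)^{1/4}.
\end{equation}
By \eqref{speed}, the integral of the right side in time is at most $C\epsilon_0$. So $\|f_t-f_*\|_{C^{14}}\leq\delta_1/2$ if $\epsilon_0$ is small, and the claim follows.

Since $T'$ was arbitrary, \eqref{speed} and \eqref{dtf} hold on $[0,T)$. Thus $T\leq\epsilon_0/c$, the maps $f_t$ converge in $C^{14}$ to a map $f_T$, and $\|f_t-f_0\|_{C^{14}}\leq C\epsilon_0$.

It remains to show that $\epsilon(t)\to0$ as $t\to T$. Suppose not, and apply Lemma \ref{energy} with $N=0$. Then $F=f$, $\Hh'=0$, and \eqref{elliptic} is trivial. Moreover $\B^2\leq C\D$ by \eqref{span}, as $J$ is now bounded below. So $\dot\Hh\leq C\Hh$ whenever $f$ is bounded in $C^{m-6}$. Using $H^m\subset C^{m-3}$, induction on $m\geq20$ bounds all derivatives of $f_t$.

The limit $f_T$ is then a smooth local diffeomorphism of degree one, hence a diffeomorphism. So $\rho_t$ converges smoothly to a symplectic form, and the flow continues past $T$ by short time existence. This contradiction shows $\epsilon(t)\to0$, and integrating \eqref{speed} completes the proof.
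\end{proof}

\section{Singular behavior on a general four-manifold}\label{general}

We now construct turning maps which are limits of diffeomorphisms. We start on $\mathbb R^4$, with the constant symplectic form for which
$$\{x_3,\cdot\}=\partial_1,\quad\{x_4,\cdot\}=\partial_2,\quad\{x_1,\cdot\}=-\partial_3,\quad\{x_2,\cdot\}=-\partial_4 .$$

\begin{lemma}\label{model}
Let $g_0$ be any constant metric on $\mathbb R^4$. There is a smooth family of maps $\phi_\lambda:\mathbb R^4\to\mathbb R^4$, $\lambda\in[0,2]$, equal to the identity outside a fixed ball, with the following properties. The map $\phi_0$ is a diffeomorphism, isotopic to the identity with compact support. The Jacobian of $\phi_\lambda$ is positive for $\lambda<1$, and is negative at the origin for $\lambda>1$. The map $\phi_1$ satisfies conditions (1)--(3) in the definition of a turning map, with $x_*=0$.
\end{lemma}

\begin{proof}
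Choose a compactly supported smooth function $k_0\geq0$, even in $z_2$, which equals $1-|z|^2$ near the origin and is less than $1$ away from the origin. For a large constant $\ell$, let
$$k(z)=k_0(z)-\tfrac12k_0(z-\ell e_2)-\tfrac12k_0(z+\ell e_2),\qquad\chi=\int_0^{z_2}k\,dz_2 .$$
Then $\chi$ has compact support. The map $\gamma_\lambda(z)=z-\lambda\chi(z)e_2$ has determinant $1-\lambda k$. Near the origin, the second component of $\gamma_1$ is the cubic
$$q(z)=z_2(z_1^2+z_3^2+z_4^2)+z_2^3/3 .$$

Choose $L\in GL^+(4,\mathbb R)$ so that $L^*g_0$ is the Euclidean metric. Every orientation preserving germ of a diffeomorphism extends to a diffeomorphism which is isotopic to the identity with compact support. Let $\Psi_1,\Psi_2$ be such extensions of the germs at the origin
$$\Psi_1(x)=(x_1(1+x_2),x_2,x_3,x_4),\qquad\Psi_2(z)=L(z_1,z_2-2z_1^2,z_3,z_4),$$
and set $\phi_\lambda=\Psi_2\circ\gamma_\lambda\circ\Psi_1$. The Jacobian of $\phi_\lambda$ is a positive function times $1-\lambda k\circ\Psi_1$. This gives all the claims except (3).

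To check (3), use orthonormal coordinates on the target. Near the origin $L^{-1}\phi_1=(f^1,f^2,x_3,x_4)$, where
$$f^1=x_1(1+x_2),\qquad f^2=q\circ\Psi_1-2(f^1)^2,\qquad q\circ\Psi_1=q(x)+O(|x|^4).$$
The differential of this map at the origin is $\mathrm{diag}(1,0,1,1)$, so $\dot J(0)$ is a positive multiple of $\partial_2\R^2(0)$. Since $\{f^1,\cdot\}=-(1+x_2)\partial_3-x_1\partial_4$ annihilates $f^1$, we have
\begin{align*}
\R^2&=(\partial_1^2+\partial_2^2)f^2+\{f^1,\{f^1,f^2\}\}\\
&=(\partial_1^2+\partial_2^2+\partial_3^2)q-4(1+x_2)^2+O(|x|^2)\\
&=-4-2x_2+O(|x|^2).
\end{align*}
Hence $\dot J(0)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\omega$ as the sum of a harmonic form and an exact form $d\alpha$. The harmonic part is real analytic, and $\alpha$ can be approximated in $C^1$ by real analytic one-forms. This gives a real analytic symplectic form $\sigma$ with $E(\sigma)<E(\omega)+\delta/3$, which is isotopic to $\omega$ along a straight line.

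Choose a Darboux chart for $\sigma$ centered at a point $o$, with brackets as above, and apply Lemma \ref{model} with $g_0=g(o)$. For small $r$, define $\hat f^\lambda:M\to M$ by $\hat f^\lambda(x)=r\phi_\lambda(x/r)$ in the chart, and by the identity elsewhere. These maps are bounded in $C^1$ independently of $r$, and differ from the identity only on a set of volume $O(r^4)$. So for small $r$,
$$\mathcal E(\hat f^\lambda)<\mathcal E(\mathrm{id})+\delta/3.$$

Replacing $(g,\sigma)$ by $(r^{-2}g,r^{-2}\sigma)$ leaves $J$ unchanged and multiplies $\dot J$ by a positive constant. In the coordinates $x/r$, the rescaled metric converges smoothly to $g_0$ on compact sets, and the rescaled symplectic form is the standard one. Hence $\hat f^1$ satisfies conditions (1)--(3) at $o$ for small $r$. Fix such an $r$.

Next, approximate $(\lambda,x)\mapsto\hat f^\lambda(x)$ in $C^4$ by a real analytic map $(\lambda,x)\mapsto f^\lambda(x)$. This is possible by polynomial approximation in $\mathbb R^{1+d}$, followed by nearest point projection to $M$. Let $\lambda_*$ be the first parameter at which $\min J(f^\lambda)=0$.

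If the approximation is good enough, then $\lambda_*$ is close to $1$, and $f_*=f^{\lambda_*}$ is $C^4$-close to $\hat f^1$. Its Jacobian is nonnegative, is positive outside a small ball around $o$, and is strictly convex in that ball. So it has exactly one zero, which is nondegenerate. Conditions (2) and (3) persist at this zero, so $f_*$ is a turning map.

For $\lambda<\lambda_*$, the map $f^\lambda$ is a local diffeomorphism homotopic to the identity, and is therefore a diffeomorphism. It is isotopic to $f^0$, hence to the identity. Thus the form $\rho_0$ defined by $(f^\lambda)^*\rho_0=\sigma$ is isotopic to $\omega$. Since $\mathcal E$ is continuous in $C^1$, Lemma \ref{lift} gives $E(\rho_0)<E(\omega)+\delta$.

Let $Z$ be given by Lemma \ref{Z}. The map $(\lambda,\zeta,x)\mapsto f^\lambda(\exp(\zeta Z)x)$ is real analytic. By compactness and the Cauchy estimates, \eqref{cauchy} holds for all the maps $f^\lambda$ with a single constant $R$. So Proposition \ref{turn} applies to $f_0=f^\lambda$ when $\lambda<\lambda_*$ is close enough to $\lambda_*$, and we can arrange $T\leq\epsilon(0)/c<\delta$.

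The two-sided bound on $\max u=1/\epsilon(t)$ follows from the proposition. The bound $|\rho_t|\leq Cu$ follows from \eqref{density}, because $df_t$ is bounded.

Finally, the limit $f_T$ is $C^{14}$-close to $f_*$, and $\min J(f_T)=0$. By the convexity argument above, $J(f_T)$ has exactly one zero $x_T$. Let $p=f_T(x_T)$. Every other point of $M$ is a regular value of $f_T$, with positive Jacobian at each preimage. Since $f_T$ has degree one, there is exactly one such preimage. Hence $f_t^{-1}$ converges in $C^{14}_{loc}(M\setminus\{p\})$ to a local diffeomorphism, and $\rho_t=(f_t^{-1})^*\sigma$ converges there in $C^2_{loc}$ to a symplectic form.
\end{proof}

\end{document}
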